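\documentclass[11pt]{article}
\usepackage{natbib,times}
\usepackage{amssymb,amsmath}
\newcommand{\E}{\mathrm{E}}
\newcommand{\PP}{\mathrm{Pr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Parisi Ultrametricity for Quantum Heisenberg, XY and Transverse-Field Spin Glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the replica overlaps of the mean-field spin-$1/2$ quantum Heisenberg spin glass are asymptotically ultrametric. The result holds at every positive temperature and in every uniform field, with no perturbation of the Hamiltonian. It also covers the quantum XY spin glass and the Sherrington--Kirkpatrick model in a transverse field. Replicas are defined as measurement outcomes, and we study their joint distribution with the Gaussian couplings. We show that every limiting overlap array satisfies the full Ghirlanda--Guerra identities, with a base measure that may be random. Nonlinear functions of the overlap are obtained from the rare spins that feel a very large local field. The proof uses neither a path integral nor a formula for the free energy, which is what allows the random interactions to be noncommuting.
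\end{abstract}

\section{Introduction}

A central prediction of Parisi's theory of spin glasses is that equilibrium states are organized hierarchically. Among three independent samples from the Gibbs state, the two smallest overlaps should be asymptotically equal \citep{mezard}. This property, called ultrametricity, is also assumed in the replica treatment of quantum spin glasses. The basic example with noncommuting interactions is the Heisenberg model on the complete graph \citep{bray,sachdev}. Its ordered phase has been studied under the ultrametric ansatz in a large-symmetry limit \citep{georges} and, numerically, for spin $1/2$ \citep{kavokine}.

For classical spins there is a well developed rigorous theory. \citet{panchenko} derived ultrametricity from the full family of identities of \citet{ghirlanda}. These identities can be enforced by a small perturbation of the Hamiltonian, also for vector spins \citep{panchenkovector}. Such a perturbation preserves the limiting free energy, but may change the overlaps. Recently, \citet{aronow} proved the identities for the unperturbed classical Sherrington--Kirkpatrick (SK) model and for mixed even $p$-spin models, through comparisons with the Parisi formula.

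Much less is known for quantum spins. When the only noncommuting term is a transverse field, a positive path integral is available. For that model there are variational formulas for the free energy \citep{adhikari,manai}, and spin glass order is known at low temperature and weak field \citep{leschke}. For general quantum systems, \citet{itoi} obtained Ghirlanda--Guerra identities for the overlap operators attached to the random terms of the Hamiltonian. Panchenko's argument, however, requires them for all functions of the overlap. For noncommuting interactions, such as those of the Heisenberg model, \citet{manai} describe the extension of Parisi's formalism as wide open. To our knowledge, ultrametricity has not been proved for either the Heisenberg or the transverse-field model.

We prove it for both. We measure the spins of independent copies of the thermal state, and treat the outcomes and the couplings as one random vector. Gaussian integration by parts then gives a predictive rule for certain bilinear observables of a new replica. The rule contains a term that we cannot compute, but we show that it is possible to condition on this term. To pass from bilinear observables to arbitrary functions of the overlap, we select spins on which the first replica exerts a very large field. In any other replica, these spins report the direction of a macroscopic vector. Repeating this nonlinear operation on fresh blocks of sites generates all the functions that are needed.

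In Section 2, we state the results and derive them from five lemmas. Section 3 describes their content for the Heisenberg and transverse-field models. Section 4 discusses related methods and the questions that remain. The lemmas are proved in the appendices.

\section{Methodology}

\subsection{The model and the main results}

Let $S^1,S^2,S^3$ be the Pauli matrices, in any order, and let $S_i^a$ denote $S^a$ acting on site $i$ of $(\mathbb{C}^2)^{\otimes N}$. Fix $\kappa\in\{1,2,3\}$ and write $S_i=(S_i^1,\dots,S_i^\kappa)$. For $\beta>0$ and a fixed Hermitian $2\times2$ matrix $G$, define
\begin{equation}\label{eqn:model}
H=\frac{\beta}{\sqrt N}\sum_{i<j}J_{ij}\,S_i\cdot S_j+\sum_{i}G_i,
\qquad Z=\Tr e^{H},\qquad \rho=e^H/Z .
\end{equation}
Here the $J_{ij}$ are independent standard normal variables, and $G_i$ is $G$ acting on site $i$. The sign and the temperature are absorbed in $H$. The cases $\kappa=3,2,1$ are the Heisenberg, XY and transverse-field SK models. We write $\langle A\rangle=\Tr\rho A$. We regard $J$ as a symmetric matrix with zero diagonal, and set $\Theta=1+\|J\|/\sqrt N$, where $\|\cdot\|$ is the operator norm. Every moment of $\Theta$ is bounded in $N$.

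At each site, choose $a\in\{1,\dots,\kappa\}$ uniformly, measure $S_i^a$, and record $\sigma_i=\pm\kappa e_a\in\R^\kappa$ according to the result, where $e_a$ is the $a$-th coordinate vector. The outcome $\sigma=(\sigma_1,\dots,\sigma_N)$ has probability
\[
p(\sigma)=\Tr\Pi_\sigma\rho>0,\qquad
\Pi_\sigma=\bigotimes_i\pi(\sigma_i),\qquad
\pi(\pm\kappa e_a)=\frac{1\pm S^a}{2\kappa}.
\]
The measurement is unbiased: $\sum_\sigma\Pi_\sigma=1$ and $\sum_\sigma\sigma_i\Pi_\sigma=S_i$. Given $J$, the replicas $\sigma^1,\sigma^2,\dots$ are independent with law $p$. The symbols $\PP$ and $\E$ refer to the joint law of the couplings and the replicas. The overlap matrix and its squared Frobenius norm are
\[
R_{ll'}=\frac1N\sum_i\sigma_i^l(\sigma_i^{l'})^t,\qquad
Q_{ll'}=|R_{ll'}|^2=\frac1{N^2}\sum_{i,j}(\sigma_i^l\cdot\sigma_j^l)(\sigma_i^{l'}\cdot\sigma_j^{l'}).
\]
Thus $(Q_{ll'})$ is a Gram array with entries in $[0,\kappa^4]$. Write $Q^{(n)}=(Q_{ll'})_{l<l'\le n}$.

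\bigskip\noindent
THEOREM 1. \emph{For every $\kappa$, $\beta$, $G$ and $\varepsilon>0$,}
\[
\lim_{N\to\infty}\PP\{Q_{12}\le\min(Q_{13},Q_{23})-\varepsilon\}=0 .
\]

Theorem 1 is a consequence of the following form of the Ghirlanda--Guerra identities.

\bigskip\noindent
THEOREM 2. \emph{Let $(Q_{ll'})_{l<l'}$ be any subsequential limit in distribution of the overlap array. On an extension of its probability space there is a random probability measure $\nu$ on $[0,\kappa^4]$ such that, for every $n\ge1$,}
\begin{equation}\label{eqn:gg}
\PP(Q_{1,n+1}\in\cdot\mid\nu,Q^{(n)})=\frac1n\Big(\nu+\sum_{l=2}^n\delta_{Q_{1l}}\Big).
\end{equation}

Throughout, $C$ denotes a constant that does not depend on $N$. It may depend on the model, on uniform bounds for the vectors under consideration, and on fixed test functions.

\subsection{A predictive rule for bilinear observables}

For $w\in\R^N$, let $M(w)=N^{-1}\sum_iw_iS_i$, and let $M_\sigma(w)=N^{-1}\sum_iw_i\sigma_i$ be its measured value. For a polynomial $P$ and a vector $w$ with bounded entries,
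\begin{equation}\label{eqn:moments}
\Big\|\sum_\sigma P(M_\sigma(w))\Pi_\sigma-P(M(w))\Big\|\le C/N
\end{equation}
for any ordering of the factors, since the terms involving distinct sites agree. Derivatives of the Gibbs operator are denoted by
\[
D(B_1,\dots,B_s)=Z^{-1}\,\partial_{t_1}\cdots\partial_{t_s}\,e^{H+t_1B_1+\dots+t_sB_s}\big|_{t=0}.
\]
The first lemma shows that adding a bounded macroscopic observable to $H$ reweights the outcomes as it would in a classical system.

\bigskip\noindent
LEMMA 1. \emph{Let $u,v\in\R^N$ have bounded entries and disjoint supports. Put $O=M(u)\cdot M(v)$ and $O_\tau=M_\tau(u)\cdot M_\tau(v)$, and let $B=S_i\cdot S_j$ with $i\ne j$. Then}
\begin{align*}
\sum_\tau\big|\Tr\Pi_\tau D(O)-O_\tau\,p(\tau)\big|&\le C\Theta N^{-1/4},\\
\sum_\tau\big|\Tr\Pi_\tau D(O,B)-O_\tau\Tr\Pi_\tau D(B)\big|&\le C\Theta N^{-1/4}.
\end{align*}

We apply the lemma with vectors that are chosen by the first replica. Fix disjoint blocks of sites $I_0,I_1,\dots$ with $|I_m|=\lfloor 2^{-m-1}N\rfloor$. A sequence, indexed by $N$, of measurable maps $u=u(\sigma,J)\in\R^N$ is \emph{admissible of order $m$} if its entries are uniformly bounded, it is supported on $I_1\cup\dots\cup I_m$, and it depends only on $\sigma$ and on the couplings with both ends in this union. Admissible vectors of all orders form a linear space. We suppress the argument $J$.

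Given an admissible $u$ and a unit vector $e\in\R^\kappa$, define
\begin{equation}\label{eqn:kernel}
K(\sigma,\tau)=M_\tau(u(\sigma))\cdot M_\tau(v(\sigma)),\qquad
v_i(\sigma)=\frac{N}{|I_0|}(e\cdot\sigma_i)1_{(i\in I_0)} .
\end{equation}
We call $K$ a \emph{kernel}, and write $K_{ll'}=K(\sigma^l,\sigma^{l'})$.

\bigskip\noindent
LEMMA 2. \emph{Let $K^{(1)},K^{(2)},\dots$ be kernels. There are functions $L^{(1)},L^{(2)},\dots$ of $(J,\sigma^1)$, each with second moment bounded in $N$, with the following property. For all $j,n\ge1$, every Lipschitz function $f$, and every smooth compactly supported function $g$ of finitely many coordinates of $L=(L^{(1)},L^{(2)},\dots)$,}
\[
\E\Big[f(Q^{(n)})\,g(L)\Big\{nK^{(j)}_{1,n+1}-\sum_{l=2}^nK^{(j)}_{1l}-L^{(j)}\Big\}\Big]\to0 .
\]

We call the variables $L^{(j)}$ labels. They contain the response of the first replica to an observable that depends on its own outcome, a situation that Lemma 1 does not cover. Because the labels are allowed in the test function, we never have to compute them or prove that they concentrate. Lemmas 1 and 2 are proved in Appendix A.

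\subsection{Generating nonlinear functions of the overlap}

The next lemma provides the nonlinear operation on admissible vectors.

\bigskip\noindent
LEMMA 3. \emph{For every admissible $w$ and $\varepsilon>0$, there is an admissible $u$ with $N^{-1}\sum_i|u_i|\le1$ such that $X=M_{\sigma^2}(w(\sigma^1))$ and $Y=M_{\sigma^2}(u(\sigma^1))$ satisfy}
\[
\limsup_{N}\PP\big\{|X|>\varepsilon,\ \big|Y-X/|X|\big|>\varepsilon\big\}\le\varepsilon .
\]

Alternating this operation with linear combinations produces every power of the overlap.

\bigskip\noindent
LEMMA 4. \emph{Suppose that $R_{12}$ converges in distribution along a sequence of values of $N$. For every integer $m\ge1$ and $\varepsilon>0$, there is a finite linear combination $K$ of kernels such that $\limsup\E|K_{12}-Q_{12}^m|\le\varepsilon$ along this sequence.}

\bigskip
Lemmas 3 and 4 are proved in Appendix B.

\medskip\noindent
\emph{Proof of Theorem 2.} Refine the given subsequence so that $R_{12}$ converges in distribution. List the countably many kernels provided by Lemma 4 for all $m$ and all $\varepsilon\in\{1,1/2,1/3,\dots\}$, and take their labels from Lemma 2. By tightness, we may refine again so that the overlaps, the variables $K^{(j)}_{1l}$ and the labels converge jointly in distribution. The labels are uniformly integrable, so in the limit
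\[
\E\Big(nK^{(j)}_{1,n+1}-\sum_{l=2}^nK^{(j)}_{1l}\ \Big|\ L,Q^{(n)}\Big)=L^{(j)}=\E(K^{(j)}_{12}\mid L).
\]
The second equality is the case $n=1$ of the first. The equality of the outer terms is preserved by linear combinations and by limits in mean. By Lemma 4, it therefore holds with $Q_{1l}^m$ in place of $K^{(j)}_{1l}$, for every $m\ge1$. Let $\nu$ be the conditional law of $Q_{12}$ given $L$. Since moments determine a law on $[0,\kappa^4]$, we obtain (\ref{eqn:gg}) conditionally on $(L,Q^{(n)})$, and hence conditionally on $(\nu,Q^{(n)})$. \hfill$\Box$

\subsection{From the predictive rule to ultrametricity}

The theorem of \citet{panchenko} assumes that $\nu$ is deterministic. We follow his strategy of duplicating replicas and comparing barycenters. In Appendix C, we obtain the duplication step for random $\nu$ directly from (\ref{eqn:gg}).

\bigskip\noindent
LEMMA 5. \emph{Consider a limiting array as in Theorem 2. If $n\ge2$ and $(a_{ll'})$ is in the support of $Q^{(n)}$, then it has an extension in the support of $Q^{(n+1)}$ with $a_{l,n+1}=a_{1l}$ for $2\le l\le n$, and $a_{1,n+1}\le\max_{2\le l\le n}a_{1l}$.}

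\bigskip\noindent
\emph{Proof of Theorem 1.} By compactness and the portmanteau theorem, it suffices to show that $Q_{12}\ge\min(Q_{13},Q_{23})$ almost surely in every limiting array. Suppose not. By exchangeability, the support of $(Q_{12},Q_{13},Q_{23})$ then contains a point $(a,b,c)$ with $a<b\le c$.

Exchangeability also allows Lemma 5 to be applied to any index. Repeated application gives a point in the support of $Q^{(3m)}$ consisting of three groups of $m$ replicas. The overlaps between groups 1 and 2, 1 and 3, and 2 and 3 are $a$, $b$ and $c$, respectively, and those within groups are at most $c$. With $\kappa^4$ on the diagonal, this is a Gram matrix, because that closed condition holds for every $N$. The three group means $x_1,x_2,x_3$ satisfy $|x_1|\le\kappa^2$ and
\[
|x_2-x_3|^2\le2(c+\kappa^4/m)-2c=2\kappa^4/m .
\]
Hence $b-a=x_1\cdot(x_3-x_2)\le\kappa^4\sqrt{2/m}$, which is false for large $m$. \hfill$\Box$

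\section{Illustrations}

\subsection{The Heisenberg spin glass}

Take $\kappa=3$ and $G=0$. The state $\rho$ is invariant under global spin rotations, so the natural overlap operator for copies $l\ne l'$ of the system is the rotation invariant one,
\[
\widehat Q_{ll'}=\frac1{N^2}\sum_{i,j}(S_i\cdot S_j)^{(l)}(S_i\cdot S_j)^{(l')} .
\]
As in (\ref{eqn:moments}), the expectation under $\rho^{\otimes n}$ of a fixed product of these operators differs by $O(1/N)$ from the conditional expectation, given $J$, of the same product of the $Q_{ll'}$. The limiting arrays in our theorems are therefore determined by the thermal state itself, and not by our choice of measurement.

For every threshold $t$, Theorem 1 shows that the relation $Q_{ll'}\ge t$ divides the limiting replicas into clusters, which are nested as $t$ varies. Theorem 2 gives information about their weights. Conditionally on $\nu$, the sequence $Q_{12},Q_{13},\dots$ follows the P\'olya urn of \citet{blackwell}, so its empirical distribution converges to a Dirichlet process with base measure $\nu$. The weight of the cluster containing the first replica thus has the conditional law $\mathrm{beta}(\gamma,1-\gamma)$, where $\gamma=\nu([t,\infty))$, read as a point mass at $\gamma$ if $\gamma\in\{0,1\}$. This is the form predicted by the Parisi ansatz.

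\subsection{The SK model in a transverse field}

Take $\kappa=1$, let $S^1$ be the diagonal Pauli matrix, and let $G=hS^1+bS^2$. The replicas are the outcomes of measuring the longitudinal spins, $R_{ll'}$ is the usual overlap, and $Q_{ll'}=R_{ll'}^2$. Theorem 1 gives
\[
\PP\{|R_{12}|\le\min(|R_{13}|,|R_{23}|)-\varepsilon\}\to0
\]
for all $\beta$, $h$ and $b$. This includes the region in which \citet{leschke} proved that the overlap does not vanish. No self-averaging of the imaginary-time self-overlap is assumed. For $b=0$, we recover the ultrametricity of absolute overlaps in the classical SK model, which is due to \citet{aronow}.

\section{Discussion}

We have proved ultrametricity for three unperturbed mean-field quantum spin glasses, two of which have noncommuting random interactions. The closest earlier work is that of \citet{aronow}. They also integrate by parts against exponentials of local fields with large parameters, and use the limiting magnetizations to separate overlap levels. They obtain the necessary conditional laws from the scalar Parisi solution. Here the alignment of a spin follows from an energy--entropy inequality, and the presence of enough large fields follows from a growth bound for an entire function. Neither step requires a solution of the model.

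Because we do not solve the model, our conclusions are in some respects weaker than the classical ones. We do not show that $\nu$ is deterministic, identify its law, or prove that the overlap array converges along the full sequence. We also do not determine the temperatures at which the hierarchy is nontrivial, and our estimates do not reach zero temperature. Theorem 2 may be useful for some of these questions, since ultrametricity is a main input to the cavity proof of the Parisi formula for classical vector spins \citep{panchenkovector}.

\appendix

\section*{Appendix A: Proofs of Lemmas 1 and 2}

We first collect some elementary bounds. Write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert--Schmidt norms. We have
\begin{equation}\label{eqn:trace}
\sum_\sigma|\Tr\Pi_\sigma A|\le\|A\|_1,\qquad
\|D(B_1,\dots,B_s)\|_1\le\prod_j\|B_j\| .
\end{equation}
The first bound follows from Cauchy--Schwarz when $A$ has rank one, and then from the singular value decomposition. The second follows from Duhamel's formula and H\"older's inequality.

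For real $f$ and $A=\sum_\sigma f(\sigma)\Pi_\sigma$,
\begin{equation}\label{eqn:kadison}
\sum_\sigma f(\sigma)^2\Pi_\sigma-A^2=\sum_\sigma(A-f(\sigma))\Pi_\sigma(A-f(\sigma))\ge0 .
\end{equation}
On Hermitian matrices, the form $\Tr AD(B)=\int_0^1\Tr(A\rho^tB\rho^{1-t})\,dt$ is positive semidefinite, and $\Tr AD(A)\le\langle A^2\rangle$. Thus $|\Tr AD(B)|^2\le\|B\|^2\sum_\sigma f(\sigma)^2p(\sigma)$. Optimizing over $f$ gives, for Hermitian $B$,
\begin{equation}\label{eqn:fisher}
\sum_\sigma\{\Tr\Pi_\sigma D(B)\}^2/p(\sigma)\le\|B\|^2 .
\end{equation}

Finally, $\|\sum_{i,j}J_{ij}A_iB_j\|\le N\|J\|\max_i\|A_i\|\max_j\|B_j\|$, as one sees by writing the sum as a block row times $J\otimes1$ times a block column. If $M$ is a component of $M(w)$ and $w$ has bounded entries, expanding the commutators gives
\begin{equation}\label{eqn:comm}
\|[H,M]\|\le C\Theta,\qquad\|[M,[H,M]]\|\le C\Theta/N .
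\end{equation}
The same bounds hold if we delete the couplings at one site, or add $sS_i\cdot S_j$ to $H$ with $|s|\le1$.

\subsection*{Proof of Lemma 1}

We use a double commutator estimate of the kind found in \citet{dyson}. Let $\rho_m$ be the eigenvalues of $\rho$, and let $M$ be a component of $M(u)$ or $M(v)$. Since $(\sqrt x-\sqrt y)^2\le(x-y)(\log x-\log y)/4$, computing in an eigenbasis gives
\[
\|[\rho^{1/2},M]\|_2^2=\sum_{m,n}|M_{mn}|^2(\sqrt{\rho_m}-\sqrt{\rho_n})^2
\le\tfrac14\big|\langle[M,[H,M]]\rangle\big|\le C\Theta/N .
\]
By the Leibniz rule, $\eta=\|[\rho^{1/2},O]\|_2\le C\Theta N^{-1/2}$.

For $0\le t\le1/2$, the number $\rho_m^t\rho_n^{1/2-t}$ lies between $\sqrt{\rho_m}$ and $\sqrt{\rho_n}$. Therefore
\[
\|\rho^tO\rho^{1-t}-O\rho\|_1\le\|\rho^tO\rho^{1/2-t}-O\rho^{1/2}\|_2\le\eta .
\]
For $t\ge1/2$, taking adjoints gives the same bound with $\rho O$ in place of $O\rho$. Also, $\|[\rho,O]\|_1\le2\eta$. Integrating over $t$, we get $\|D(O)-O\rho\|_1\le3\eta$.

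The supports of $u$ and $v$ are disjoint, so $O=\sum_\tau O_\tau\Pi_\tau$. By Cauchy--Schwarz and (\ref{eqn:kadison}),
\[
\sum_\tau|\Tr\Pi_\tau(O-O_\tau)\rho|\le\Big\langle\sum_\tau O_\tau^2\Pi_\tau-O^2\Big\rangle^{1/2}\le CN^{-1/2},
\]
because the terms with four distinct sites cancel. With (\ref{eqn:trace}), this proves the first inequality with the stronger bound $C\Theta N^{-1/2}$.

The same argument applies to $H+sB$ for $|s|\le1$, whose partition function is at most $e^\kappa Z$. Hence the vector $F(s)$ with coordinates
\[
F_\tau(s)=Z^{-1}\Tr\Pi_\tau\big(\partial_te^{H+sB+tO}|_{t=0}-O_\tau e^{H+sB}\big)
\]
has $\ell^1$ norm at most $C\Theta N^{-1/2}$. By (\ref{eqn:trace}), applied to $H+sB$, the $\ell^1$ norm of $F''(s)$ is at most $C$. Taylor's formula at $s=N^{-1/4}$ bounds the $\ell^1$ norm of $F'(0)$ by $C\Theta N^{-1/4}$. This is the second inequality. \hfill$\Box$

\subsection*{Proof of Lemma 2}

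\emph{Step 1: conditioning on a few sites.} We use the pinning argument of \citet{montanari} and \citet{raghavendra}. Let $\mathcal H_r$ be the conditional entropy of $\sigma_{r+1}$ given $(J,\sigma_1,\dots,\sigma_r)$. By symmetry between sites, $\mathcal H_r-\mathcal H_{r+1}$ is the conditional mutual information of $\sigma_i$ and $\sigma_j$ given the same variables, for any distinct $i,j>r$. These differences sum to at most $\log2\kappa$. We can thus choose $r=r_N\le\log\log N$ for which the difference tends to zero. Put $\omega(\sigma)=(\sigma_1,\dots,\sigma_r)$ and
\[
V(J,\omega)=\frac1{N^2}\sum_{a=1}^\kappa\sum_{i,j}\big|\mathrm{cov}(e_a\cdot\sigma_i,\ e_a\cdot\sigma_j\mid J,\omega)\big| .
\]
Pinsker's inequality gives $\E V\to0$. Given $(J,\omega)$, any Lipschitz function of finitely many $M_\sigma(w)$ has variance at most $CV$, uniformly over fixed vectors $w$ with bounded entries.

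\medskip\noindent
\emph{Step 2: the labels.} For a kernel (\ref{eqn:kernel}), define
\[
\partial^\sigma=\frac1{\beta N^{3/2}}\sum_{i,j}u_i(\sigma)v_j(\sigma)\frac{\partial}{\partial J_{ij}},\qquad
\xi(\sigma)=\frac1{\beta N^{3/2}}\sum_{i,j}u_i(\sigma)v_j(\sigma)J_{ij}.
\]
Then $|\xi(\sigma)|\le C\Theta$, and $\partial^\sigma H=O^\sigma$, where $O^\sigma=M(u(\sigma))\cdot M(v(\sigma))$. Only couplings with one end in $I_0$ are differentiated, and no admissible vector depends on these. Set
\[
c(\sigma)=\frac{\Tr\Pi_\sigma D(O^\sigma)}{p(\sigma)}-\xi(\sigma),\qquad
\bar c(J,\omega)=\E\{c(\sigma)\mid J,\omega\}.
\]
The label of the kernel is $\bar c(J,\omega(\sigma^1))$. We have
\[
|\Tr\Pi_\sigma D(O^\sigma)|\le CN^{-2}\sum_{i\ne j}|\Tr\Pi_\sigma D(S_i\cdot S_j)|,
\]
so (\ref{eqn:fisher}) gives $\E\bar c^{\,2}\le\E c^2\le C$.

\medskip\noindent
\emph{Step 3: the labels have small derivatives.} Let $\partial^\sigma$, $O^\sigma$ and $K$ belong to one kernel, and let $O_*^\tau$, $\xi_*$, $c_*$ and $\bar c_*$ belong to a second, possibly the same. Write $p(\omega)$ for the probability of $\omega$ given $J$. Then
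\[
p(\omega)\bar c_*=\sum_{\tau:\,\omega(\tau)=\omega}\{\Tr\Pi_\tau D(O_*^\tau)-\xi_*(\tau)p(\tau)\}.
\]
Differentiate this identity. The derivatives of $Z^{-1}$ cancel, leaving
\begin{align*}
p(\omega)\,\partial^\sigma\bar c_*=\sum_{\tau:\,\omega(\tau)=\omega}\big[&\Tr\Pi_\tau D(O^\sigma,O_*^\tau)-\{\xi_*(\tau)+\bar c_*\}\Tr\Pi_\tau D(O^\sigma)\\
&-p(\tau)\,\partial^\sigma\xi_*(\tau)\big].
\end{align*}
Here $|\partial^\sigma\xi_*(\tau)|\le C/N$. Expand $O_*^\tau$ in the operators $S_i\cdot S_j$, whose coefficients are at most $CN^{-2}$ uniformly in $\tau$, and apply Lemma 1 with the fixed operator $O^\sigma$. When $\bar c_*$ lies in a fixed bounded set, the right side becomes
\[
\sum_{\tau:\,\omega(\tau)=\omega}p(\tau)K(\sigma,\tau)\{c_*(\tau)-\bar c_*\}+O(\Theta^2N^{-1/4}).
\]
The sum is $p(\omega)$ times a conditional covariance. By Step 1, uniformly in $\sigma$,
\[
|\partial^\sigma\bar c_*|\le CV^{1/2}\,\E(c_*^2\mid J,\omega)^{1/2}+C\Theta^2N^{-1/4}/p(\omega).
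\]
Now $\E\{1/p(\omega)\mid J\}=(2\kappa)^r\le(\log N)^2$. Since $g$ has compact support, Cauchy--Schwarz and the chain rule give
\begin{equation}\label{eqn:frozen}
\E|\partial^{\sigma^1}g(L)|\to0 .
\end{equation}

\noindent
\emph{Step 4: integration by parts.} For fixed $\sigma^1,\dots,\sigma^n$, apply Gaussian integration by parts in the direction $\partial^{\sigma^1}$ to $f(Q^{(n)})g(L)\prod_lp(\sigma^l)$, and then sum over the outcomes. The factor $f$ does not depend on $J$, and
\[
\partial^\sigma p(\tau)=\Tr\Pi_\tau D(O^\sigma)-\langle O^\sigma\rangle p(\tau),\qquad
\langle O^\sigma\rangle=\sum_\tau K(\sigma,\tau)p(\tau).
\]
Use Lemma 1 for the replicas $l\ge2$, and the definition of $c$ for $l=1$. This yields
\[
\E\Big[fg\Big\{nK_{1,n+1}-\sum_{l=2}^nK_{1l}-c(\sigma^1)\Big\}\Big]=\E(f\,\partial^{\sigma^1}g)+o(1),
\]
which tends to zero by (\ref{eqn:frozen}). Finally, condition on $J$, $\omega(\sigma^1)$ and $\sigma^2,\dots,\sigma^n$. Then $g$ is constant, $c-\bar c$ has mean zero, and $f$ has variance at most $CV$. Hence $|\E\{fg(c-\bar c)\}|\le C(\E V)^{1/2}\to0$, and $c$ may be replaced by the label. \hfill$\Box$

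\section*{Appendix B: Proofs of Lemmas 3 and 4}

\subsection*{Proof of Lemma 3}

If $|X|>\varepsilon$, then $|w|\ge\varepsilon\sqrt N/\kappa$. When the latter inequality holds, replace $w$ by $\sqrt Nw/|w|$. Otherwise, replace it by the positive multiple of the indicator of $I_1$ with norm $\sqrt N$. The new vector is admissible. On the original event $|X|>\varepsilon$, the direction of $X$ is unchanged and its norm stays bounded below. After decreasing $\varepsilon$, we may thus assume that $|w|^2=N$.

Let $w=w(\sigma^1)$ have order $m$, and put $I=I_{m+1}$. For $k\in I$, we have $w_k=0$, and the map $w$ does not depend on the row $J_k=(J_{kj})_j$. Define
\[
y_k=\frac{J_k\cdot w}{\sqrt N},\qquad
J_k^\perp=J_k-\frac{y_kw}{\sqrt N},\qquad
h_k=\frac1{\sqrt N}\sum_jJ^\perp_{kj}S_j,\qquad
T_k=S_k\cdot M(w).
\]
The random terms of $H$ at site $k$ add up to $\beta y_kT_k+\beta S_k\cdot h_k$, and $\|T_k\|\le\kappa$. Put $q_k=\langle h_k\cdot h_k\rangle^{1/2}$, where thermal expectations are taken with $(J,\sigma^1)$ fixed. Fix a small $\eta>0$.

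\medskip\noindent
\emph{Step 1: a spin aligns when $y_k$ is much larger than $q_k$.} Every matrix $A$ satisfies
\[
\langle A^*[H,A]\rangle=\sum_{m,n}|A_{mn}|^2\rho_n\log(\rho_m/\rho_n)\le\langle AA^*\rangle\le\|A\|^2 .
\]
This is a weak form of the energy--entropy inequality for equilibrium states; see \citet{fannes}. Let $\phi$ be a real polynomial, and take $A_a=S_k^a\phi(T_k)$ for $a=1,2,3$. Since $\sum_{a=1}^3S^aS^bS^a=-S^b$,
\[
\sum_{a=1}^3A_a^*[T_k,A_a]=-4T_k\phi(T_k)^2 .
\]
By (\ref{eqn:comm}), the part of $H$ that does not involve $J_k$ has a commutator with $A_a$ of norm at most $C\Theta$. Each component of $h_k$ commutes with the operators at site $k$, and its commutator with a component of $M(w)$ has norm at most $CN^{-3/2}\sum_j|J_{kj}^\perp|\le C\Theta$. Moving $h_k$ to the right and using Cauchy--Schwarz, we get $|\langle A_a^*[S_k\cdot h_k,A_a]\rangle|\le C(\Theta+q_k)$. Consequently,
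\[
-y_k\langle T_k\phi(T_k)^2\rangle\le C(\Theta+q_k).
\]
By the Weierstrass theorem, choose $\phi$ so that $-t\phi(t)^2\ge\max(-t,0)-\eta$ on $[-\kappa,\kappa]$.

The Pauli relations give $T_k^2=M(w)\cdot M(w)+O(1/N)$. By (\ref{eqn:moments}) and polynomial approximation, $\langle|T_k|\rangle=\E(|X|\mid J,\sigma^1)+o(1)$, uniformly. Since $|t|-t=2\max(-t,0)$, we conclude that, for $y_k>0$,
\begin{equation}\label{eqn:align}
\E(|X|\mid J,\sigma^1)-\langle T_k\rangle\le2\eta+C(\Theta+q_k)/y_k+o(1).
\end{equation}

\noindent
\emph{Step 2: shifting a row.} Let $a\in\mathbb C^N$ satisfy $a_k=0$ and $\max_j|a_j|\le A$. Taylor expansion gives
\begin{equation}\label{eqn:majorant}
\big|Z^{-1}\Tr\Pi_\sigma e^{H+\beta S_k\cdot M(a)}\big|\le\bar p_A(\sigma),\qquad
\sum_\sigma\bar p_A(\sigma)\le e^{\beta\kappa A},
\end{equation}
where the second bound follows from (\ref{eqn:trace}) and
\[
\bar p_A(\sigma)=\sum_{s\ge0}\frac{(\beta A)^s}{s!\,N^s}\sum_{j_1,\dots,j_s\ne k}
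\big|\Tr\Pi_\sigma D(S_k\cdot S_{j_1},\dots,S_k\cdot S_{j_s})\big| .
\]
The majorant does not depend on $a$, so it can be used when $a$ depends on the outcomes.

For real $a$, let $p^a$ be the law of the outcome when $H$ is replaced by $H+\beta S_k\cdot M(a)$. This replacement is the shift $J_k\mapsto J_k+a/\sqrt N$, and it changes $\log Z$ by at most $\beta\kappa A$. Suppose that $a$ and an event $\mathcal E$ are determined by $\sigma^1,\sigma^2$ and the couplings outside row $k$. Shifting the Gaussian row separately for each pair of outcomes gives
\begin{equation}\label{eqn:shift}
\E\Big[1_{\mathcal E}\exp\Big(\frac{J_k\cdot a}{\sqrt N}-\frac{|a|^2}{2N}\Big)\Big]
=\E\sum_{\sigma^1,\sigma^2}1_{\mathcal E}\,p^a(\sigma^1)p^a(\sigma^2)\le e^{4\beta\kappa A}.
\end{equation}

\noindent
\emph{Step 3: a weight that selects the required sites.} For a large number $\Lambda$, let
\[
U_k=\int_\Lambda^{3\Lambda}e^{\lambda y_k-\lambda^2/2}\,d\lambda,\qquad
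\bar U=\frac1{|I|}\sum_{k\in I}U_k .
\]
The constants $C$ and $c_0>0$ below do not depend on $\Lambda$. By (\ref{eqn:shift}), $\E U_k^2$ is bounded in $N$ for fixed $\Lambda$. Call $k$ \emph{good} if $y_k\ge\Lambda/4$ and $q_k\le\Lambda^{7/8}$. We claim that, for large $\Lambda$,
\begin{equation}\label{eqn:bad}
\E\{U_k1_{(k\text{ not good})}\}\le e^{-c_0\Lambda^{7/4}} .
\end{equation}

If $y_k<\Lambda/4$, then $U_k\le2\Lambda e^{-\Lambda^2/4}$. To treat $q_k$, let $z=N^{-1/2}\sum_jJ^\perp_{kj}\sigma_j^2$ be the value of $h_k$ measured in the second replica. Each component of $z$ equals $J_k\cdot a'/\sqrt N$, where $a'$ has bounded entries, $a'_k=0$, $a'\cdot w=0$, and $a'$ does not depend on row $k$. Apply (\ref{eqn:shift}) with $a=\lambda w\pm\sqrt\kappa\,ta'$ and integrate over $\lambda$. For $t\ge1$, this gives
\[
\E\{U_k\cosh(t|z|)\}\le e^{C(t^2+\Lambda)} .
\]
By (\ref{eqn:kadison}), $q_k^2\le\E(|z|^2\mid J,\sigma^1)$. The function $x\mapsto\cosh(t\sqrt x)$ is increasing and convex, so the same bound holds for $\E\{U_k\cosh(tq_k)\}$. Markov's inequality, with $t$ a small multiple of $\Lambda^{7/8}$, proves (\ref{eqn:bad}).

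\medskip\noindent
\emph{Step 4: the total weight is not too small.} Put $\delta=e^{-\Lambda^{3/2}}$. We show that
\begin{equation}\label{eqn:mass}
\lim_{\Lambda\to\infty}\limsup_N\PP(\bar U<\delta)=0 .
\end{equation}
Let $\mathcal E_k=\{\bar U-U_k/|I|<\delta\}$. This event contains $\{\bar U<\delta\}$. It is determined by $\sigma^1$ and the couplings outside row $k$, because $w_k=0$. Define
\[
\Psi(\lambda)=\frac1{|I|}\sum_{k\in I}\E\sum_{\sigma^1}1_{\mathcal E_k}\,Z^{-1}\Tr\Pi_{\sigma^1}e^{H+\lambda\beta T_k}.
\]
By (\ref{eqn:majorant}), $\Psi$ is entire and $|\Psi(\lambda)|\le e^{C|\lambda|}$. It is nonnegative on the real axis, and $\PP(\bar U<\delta)\le\Psi(0)\le1$. The identity in (\ref{eqn:shift}), with $a=\lambda w$, gives
\[
e^{-C\Lambda}\int_\Lambda^{3\Lambda}\Psi(\lambda)\,d\lambda
\le\frac1{|I|}\sum_{k\in I}\E(1_{\mathcal E_k}U_k)
\le\delta+\frac{\E\max_kU_k}{|I|}.
\]
The second inequality holds because $\bar U\le\delta+\max_kU_k/|I|$ whenever some $\mathcal E_k$ occurs. The bound on $\E U_k^2$ makes the right side at most $2\delta$ for large $N$.

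The entire function $\Psi_1(\lambda)=\int_0^1\Psi(\lambda+s)\,ds$ is therefore bounded in modulus by $e^{C\Lambda}$ on the disc $|\lambda|\le3\Lambda$, and by $2\delta e^{C\Lambda}$ on $[\Lambda,2\Lambda]$. We use the two-constants theorem \citep[Chapter 4]{ransford} in the following form. If an entire function is bounded in modulus by $B$ on this disc and by $\delta'B\le B$ on this segment, its modulus at $0$ is at most $(\delta')^\theta B$. Here $\theta>0$ is the harmonic measure at $0$ of the segment in the slit disc, which does not depend on $\Lambda$. Thus $\Psi_1(0)\le e^{C\Lambda}(2\delta)^\theta$. Cauchy's estimate gives $|\Psi'|\le C$ on $[0,1]$, and since $\Psi\ge0$ there, $\Psi(0)^2\le C\Psi_1(0)$. This proves (\ref{eqn:mass}).

\medskip\noindent
\emph{Step 5: construction of $u$.} For a large truncation level $A$, let
\[
u_k=\frac N{|I|}\,\frac{U_k1_{(U_k\le A)}}{\max(\bar U,\delta)}\quad(k\in I),\qquad u_k=0\quad(k\notin I).
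\]
This vector is admissible of order $m+1$, and $N^{-1}\sum_k|u_k|\le1$. Moreover,
\[
\E\frac1N\sum_{k\text{ good}}u_k\ge\PP(\bar U\ge\delta)-\frac1\delta\Big(e^{-c_0\Lambda^{7/4}}+\frac{\max_k\E U_k^2}A\Big).
\]
Choosing first $\Lambda$ and then $A$ large, we make this at least $1-\eta$ for large $N$. The supports of $u$ and $w$ are disjoint, so $\E(X\cdot Y\mid J,\sigma^1)=N^{-1}\sum_ku_k\langle T_k\rangle$. Use (\ref{eqn:align}) at the good sites, and the bounds $|X|\le\kappa$ and $\|T_k\|\le\kappa$ for the remaining mass. If $\Lambda$ was chosen large enough,
\[
\limsup_N\E(|X|-X\cdot Y)\le2\eta+2\kappa\eta+C\Lambda^{-1/8}\le9\eta .
\]

For every unit vector $e$, we have $\|e\cdot M(u)\|\le1$. By (\ref{eqn:moments}), $\limsup_N\E(e\cdot Y)^{2s}\le1$ for every positive integer $s$. As $Y$ is bounded, it follows that $\E\max(|Y|^2-1,0)\to0$. Finally,
\[
|X|\,\big|Y-X/|X|\big|^2=2(|X|-X\cdot Y)+|X|(|Y|^2-1).
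\]
By Markov's inequality, the upper limit in the lemma is at most $18\eta/\varepsilon^3$. Take $\eta=\varepsilon^4/18$. \hfill$\Box$

\subsection*{Proof of Lemma 4}

Let $\mu$ be the restriction to $\{R\ne0\}$ of the limiting law of $R_{12}$. By Fubini's theorem, there is an orthonormal basis $e_1',\dots,e_\kappa'$ such that every $r_a(R)=R^te_a'$ is nonzero $\mu$-almost everywhere. Put $n_a=r_a/|r_a|$, and note that $Q=|R|^2=\sum_a|r_a|^2$.

All functions of $R$ in this proof are bounded, Borel, and continuous $\mu$-almost everywhere. Call such an $\R^\kappa$-valued function $F$ \emph{realizable} if, for every $\varepsilon>0$, some admissible $u$ satisfies
\[
\limsup_N\PP\{|R_{12}|>\varepsilon,\ |M_{\sigma^2}(u(\sigma^1))-F(R_{12})|>\varepsilon\}\le\varepsilon .
\]
Realizable functions form a linear space. By the portmanteau theorem, this space is closed under $\mu$-almost everywhere limits within our class of functions. It has two further properties.

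First, $r_a$ is realizable. Take $u_i(\sigma)=(N/|I_1|)(e_a'\cdot\sigma_i)1_{(i\in I_1)}$. The pairs $(\sigma_i^1,\sigma_i^2)$ are exchangeable in $i$, so the average over $I_1$ and the average over all sites differ by a quantity tending to zero in mean square. For the same reason, the vector $v$ in (\ref{eqn:kernel}), with $e=e_a'$, satisfies
\begin{equation}\label{eqn:block}
\E|M_{\sigma^2}(v(\sigma^1))-r_a(R_{12})|\to0 .
\end{equation}

Second, if $F$ is realizable and nonzero $\mu$-almost everywhere, then $F/|F|$ is realizable, by vectors with $N^{-1}\sum_i|u_i|\le1$. This follows from Lemma 3, since $\limsup_N\PP\{|R_{12}|>\varepsilon,\ |F(R_{12})|\le\eta\}$ tends to zero with $\eta$.

Let $\mathcal A_a$ be the linear space of scalar functions $g$ for which $gn_a$ is realizable. It contains $|r_a|$ and $1$. Suppose that $g\in\mathcal A_a$ and $\mu(g=t)=0$. Normalizing $(g-t)n_a$ shows that $\operatorname{sign}(g-t)$, and hence $1_{(g>t)}$, belongs to $\mathcal A_a$. By approximation with step functions, $\mathcal A_a$ contains every continuous function of $g$. In particular it contains $g^2$, so it is an algebra.

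These algebras coincide. Indeed, if $\chi\in\mathcal A_b$ is an indicator function, then for $s>1$ the function
\[
\frac{n_a+s\chi n_b}{|n_a+s\chi n_b|}-\chi n_b
\]
is realizable, and it converges to $(1-\chi)n_a$ as $s\to\infty$. Thus $\chi\in\mathcal A_a$. Every element of $\mathcal A_b$ is a uniform limit of linear combinations of indicators in $\mathcal A_b$, so $\mathcal A_b\subset\mathcal A_a$. It follows that $Q$ and $g_a=Q^{m-1}|r_a|$ belong to $\mathcal A_a$.

For $t$ with $\mu(g_a=t)=0$, realize $\operatorname{sign}(g_a-t)n_a$ by vectors $u$ with $N^{-1}\sum_i|u_i|\le1$, so that $|M_{\sigma^2}(u)|\le\kappa$. By (\ref{eqn:block}), the associated kernels with $e=e_a'$ approximate $\operatorname{sign}(g_a-t)|r_a|$ arbitrarily well in mean. The event $|R_{12}|\le\varepsilon$ contributes at most $(\kappa+1)\varepsilon+o(1)$ to the error. Linear combinations of the functions $\operatorname{sign}(g_a-t)$ approximate $g_a$ uniformly. Hence linear combinations of kernels approximate $\sum_ag_a|r_a|=Q^m$. \hfill$\Box$

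\section*{Appendix C: Proof of Lemma 5}

Fix $\varepsilon>0$, and put $t=\max_{2\le l\le n}a_{1l}+\varepsilon$ and $\gamma=\nu([t,\infty))$. Let $\Omega$ be the event that $|Q_{ll'}-a_{ll'}|<\varepsilon$ for all $l<l'\le n$. It has positive probability. For $j=1$ or $j>n$, let
\[
\mathcal B_j=\{|Q_{lj}-a_{1l}|<\varepsilon\ \text{ for }2\le l\le n\}.
\]
We claim that $\Omega\cap\mathcal B_{n+1}\cap\{Q_{1,n+1}<t\}$ has positive probability. The lemma follows from this claim by letting $\varepsilon\to0$, since the support of $Q^{(n+1)}$ is compact.

Suppose that the probability is zero. By exchangeability, it is then zero with any $j>n$ in place of $n+1$. Let
\[
\Omega_m=\Omega\cap\{Q_{1j}<t\ \text{ for }n<j\le n+m\}.
\]
Almost surely on $\Omega_m$, the event $\mathcal B_1$ occurs and none of $\mathcal B_{n+1},\dots,\mathcal B_{n+m}$ does. These $m+1$ events are exchangeable, so $\PP(\Omega_m)\le1/(m+1)$.

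On the other hand, $Q_{1l}<t$ on $\Omega$ for $2\le l\le n$. Repeated use of (\ref{eqn:gg}) gives
\[
\PP(\Omega_m)=\E\Big[1_\Omega\prod_{j=n}^{n+m-1}\Big(1-\frac\gamma j\Big)\Big].
\]
The case $n=1$ of (\ref{eqn:gg}) gives $\PP(Q_{12}<t,\ \gamma=1)=0$, so $\gamma<1$ almost surely on $\Omega$. For fixed $\gamma<1$, the product is of order $m^{-\gamma}$. Fatou's lemma now yields $m\PP(\Omega_m)\to\infty$, a contradiction. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem[Adhikari and Brennecke(2020)]{adhikari}
Adhikari, A. and Brennecke, C. (2020), ``Free energy of the quantum Sherrington--Kirkpatrick spin-glass model with transverse field,'' \emph{Journal of Mathematical Physics}, 61, 083302.

\bibitem[Aronow and Lopatto(2026)]{aronow}
Aronow, P. M. and Lopatto, P. (2026), ``Overlap structure of mixed even $p$-spin models,'' arXiv:2609.17442.

\bibitem[Blackwell and MacQueen(1973)]{blackwell}
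Blackwell, D. and MacQueen, J. B. (1973), ``Ferguson distributions via P\'olya urn schemes,'' \emph{The Annals of Statistics}, 1, 353--355.

\bibitem[Bray and Moore(1980)]{bray}
Bray, A. J. and Moore, M. A. (1980), ``Replica theory of quantum spin glasses,'' \emph{Journal of Physics C}, 13, L655--L660.

\bibitem[Dyson et~al.(1978)]{dyson}
Dyson, F. J., Lieb, E. H., and Simon, B. (1978), ``Phase transitions in quantum spin systems with isotropic and nonisotropic interactions,'' \emph{Journal of Statistical Physics}, 18, 335--383.

\bibitem[Fannes and Verbeure(1977)]{fannes}
Fannes, M. and Verbeure, A. (1977), ``Correlation inequalities and equilibrium states,'' \emph{Communications in Mathematical Physics}, 55, 125--131.

\bibitem[Georges et~al.(2000)]{georges}
Georges, A., Parcollet, O., and Sachdev, S. (2000), ``Mean field theory of a quantum Heisenberg spin glass,'' \emph{Physical Review Letters}, 85, 840--843.

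\bibitem[Ghirlanda and Guerra(1998)]{ghirlanda}
Ghirlanda, S. and Guerra, F. (1998), ``General properties of overlap probability distributions in disordered spin systems. Towards Parisi ultrametricity,'' \emph{Journal of Physics A}, 31, 9149--9155.

\bibitem[Itoi(2016)]{itoi}
Itoi, C. (2016), ``General properties of overlap operators in disordered quantum spin systems,'' arXiv:1604.06534.

\bibitem[Kavokine et~al.(2024)]{kavokine}
Kavokine, N., M\"uller, M., Georges, A., and Parcollet, O. (2024), ``Exact numerical solution of the fully connected classical and quantum Heisenberg spin glass,'' \emph{Physical Review Letters}, 132, 016501.

\bibitem[Leschke et~al.(2021)]{leschke}
Leschke, H., Manai, C., Ruder, R., and Warzel, S. (2021), ``Existence of replica-symmetry breaking in quantum glasses,'' \emph{Physical Review Letters}, 127, 207204.

\bibitem[Manai and Warzel(2024)]{manai}
Manai, C. and Warzel, S. (2024), ``A Parisi formula for quantum spin glasses,'' arXiv:2403.06155.

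\bibitem[M\'ezard et~al.(1984)]{mezard}
M\'ezard, M., Parisi, G., Sourlas, N., Toulouse, G., and Virasoro, M. (1984), ``Nature of the spin-glass phase,'' \emph{Physical Review Letters}, 52, 1156--1159.

\bibitem[Montanari(2008)]{montanari}
Montanari, A. (2008), ``Estimating random variables from random sparse observations,'' \emph{European Transactions on Telecommunications}, 19, 385--403.

\bibitem[Panchenko(2013)]{panchenko}
Panchenko, D. (2013), ``The Parisi ultrametricity conjecture,'' \emph{Annals of Mathematics}, 177, 383--393.

\bibitem[Panchenko(2018)]{panchenkovector}
Panchenko, D. (2018), ``Free energy in the mixed $p$-spin models with vector spins,'' \emph{The Annals of Probability}, 46, 865--896.

\bibitem[Raghavendra and Tan(2012)]{raghavendra}
Raghavendra, P. and Tan, N. (2012), ``Approximating CSPs with global cardinality constraints using SDP hierarchies,'' in \emph{Proceedings of the 23rd ACM--SIAM Symposium on Discrete Algorithms}, 373--387.

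\bibitem[Ransford(1995)]{ransford}
Ransford, T. (1995), \emph{Potential Theory in the Complex Plane}, Cambridge University Press.

\bibitem[Sachdev and Ye(1993)]{sachdev}
Sachdev, S. and Ye, J. (1993), ``Gapless spin-fluid ground state in a random quantum Heisenberg magnet,'' \emph{Physical Review Letters}, 70, 3339--3342.

\end{thebibliography}

\end{document}
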